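\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathfrak h}
\newcommand{\X}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lu}{L^2_{\rm u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Soliton resolution under partial confinement]
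{Soliton resolution for the cubic NLS under generic partial confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic Schr\"odinger equation in a straight three-dimensional waveguide, described by a potential and a Kerr coefficient which are Schwartz functions of the two transverse variables. For a Baire generic guide, we prove that every solution either blows up, in finite or infinite time, or decomposes for all large times into decoupled solitary waves and a remainder which is small in $L^q$, $2<q<6$. No assumption is made on the size or the symmetry of the data, or on any linearized operator. The main step is a Liouville theorem: a solution which neither receives nor emits transverse radiation is a single solitary wave. Its proof relies on small inclusions placed outside the guide, complex analysis in time and unique continuation.
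\end{abstract}

\subjclass[2020]{35Q55, 35B40, 35C08, 35B60}
\keywords{NLS; partial confinement; soliton resolution; nonradiative solutions; unique continuation.}

\maketitle

\section{Introduction}

This paper is devoted to the large time behavior of the solutions to
\begin{equation}\label{GP}
\begin{cases}
i\pa_t u=Hu-a(y)|u|^2u,\quad x=(y,z)\in\R^2\times\R,\quad t\in\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $H:=-\Delta_y+V(y)-\pa_z^2$. We call the pair $(V,a)$ a \emph{guide}, and take it in
\[
\cG=\big\{(V,a)\in\mathcal S(\R^2;\R)^2:\ a\ge0\big\},
\]
which is a complete metrizable space for the Schwartz topology. Equation \eqref{GP} is a model for pulses in a multimode optical fiber, and for an attractive condensate in a cigar-shaped trap of finite depth. For instance, $V$ may be a partial harmonic potential $|y|^2-R^2$ on a large disc, and $a$ may be constant on that disc.

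The Cauchy problem is locally well-posed in $H^1(\R^3)$, see \cite{Caz}. The maximal solution $u\in C((-T_-,T_+);H^1)$ conserves the mass, the longitudinal momentum and the energy,
\[
\int|u|^2dx,\qquad \IM\int\bar u\,\pa_zu\,dx,\qquad \frac12\int\Big(|\nabla u|^2+V|u|^2-\frac a2|u|^4\Big)dx .
\]
The equation is invariant under phase rotations, and under translations and Galilean transforms in $z$. The corresponding special solutions are the following.

\begin{definition}
A \emph{solitary wave} is a solution of the form
\[
e^{i(cz/2-c^2t/4+\omega t)}Q(y,z-ct),\qquad HQ+\omega Q=a|Q|^2Q,
\]
with $c,\omega\in\R$ and $Q\in H^1(\R^3)$, possibly $Q=0$.
\end{definition}

\begin{definition}\label{def:res}
A solution $u$ \emph{resolves into solitary waves} if $T_+=\infty$, $\Lambda:=\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$, and every sequence $t_n\to\infty$ has a subsequence with the following property. There are an at most countable family of solitary waves $v^j$, with $\sum_j\|v^j(0)\|_{H^1}^2\le\Lambda^2$, and points $z_n^j\in\R$, with $|z^j_n-z^l_n|\to\infty$ for $j\ne l$, such that
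\[
u(t_n+t,y,z+z_n^j)\longrightarrow v^j(t,y,z)\quad\text{in }L^2_{\rm loc}(\R^3),
\]
locally uniformly in $t$, and, for all $2<q<6$,
\begin{equation}\label{res}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j\le J}v^j(0,y,z-z_n^j)\Big\|_{L^q(\R^3)}=0 .
\end{equation}
\end{definition}

For partial harmonic confinement, scattering in the defocusing case goes back to Antonelli--Carles--Silva \cite{ACS}; see \cite{CG} for general potentials of one variable. In the focusing case, Ardila--Carles \cite{AC} proved that below the ground states a solution either scatters or blows up, in finite or infinite time, and Liu--Ma--Song--Zheng \cite{LMSZ} extended this to all dimensions. Both works need a single confined direction and a nonlinearity which is mass supercritical in the free variables. The cubic equation with two confined directions is different: it has orbitally stable solitary waves of arbitrarily small mass \cite{BBJV}, so no scattering threshold exists. There, and above the ground states in general, scattering is expected to be replaced by soliton resolution. Our main result establishes this for generic guides, at all energies.

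\begin{theorem}\label{Th1}
There is a dense $G_\delta$ subset $\cG_0$ of $\cG$ with the following property. Let $(V,a)\in\cG_0$, $u_0\in H^1(\R^3)$, and let $u$ be the solution to \eqref{GP}. Then exactly one of the following cases occurs:
\begin{enumerate}
\item $T_+<\infty$, and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T_+$.
\item $T_+=\infty$, and $\limsup_{t\to\infty}\|\nabla u(t)\|_{L^2}=\infty$.
\item $u$ resolves into solitary waves.
\end{enumerate}
The same holds for negative times.
\end{theorem}

For data which are small in $H^1$, the conservation laws exclude the first two cases. Theorem~\ref{Th1} is deduced from a rigidity result for solutions which exchange no radiation with the exterior of the guide.

\begin{definition}
We denote by $\cN(V,a)$ the set of \emph{nonradiative} solutions. These are the $v\in L^\infty(\R;H^1)$ which solve the equation in \eqref{GP} in the sense of distributions, and satisfy $e^{-it\Delta}v(t)\rightharpoonup0$ in $L^2(\R^3)$ both as $t\to+\infty$ and as $t\to-\infty$.
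\end{definition}

\begin{theorem}\label{Th2}
If $(V,a)\in\cG_0$, every element of $\cN(V,a)$ is a solitary wave.
\end{theorem}

\begin{remark}
An $H^1$-bounded solution is nonradiative if its orbit is precompact in $L^2$ modulo translations, or if it is asymptotic in $L^2$, in both time directions, to finite sums of solitary waves. Hence a generic guide carries no breather, and no collision of solitary waves is elastic. Some restriction on the guide is needed in Theorem~\ref{Th2}: it fails if $a=0$ and $-\Delta_y+V$ has a negative eigenvalue.
\end{remark}

\begin{remark}
We state what is not proved. The decay of $V$ and $a$ is essential, so the exact harmonic potential of \cite{AC} is not covered. The argument does not exhibit an explicit element of $\cG_0$. The solitary waves in \eqref{res} may depend on the sequence $t_n$, and we do not show that the remainder is asymptotically free. When $-\Delta_y+V$ has a negative eigenvalue, the remainder may contain guided waves, for which the cubic nonlinearity is of long range.
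\end{remark}

Soliton resolution is known for the one-dimensional cubic equation, for generic localized data, by complete integrability \cite{BJM}, and for some energy critical wave equations, see e.g.\ \cite{DKM}. For non-integrable Schr\"odinger equations and large data, Tao \cite{Tao1,Tao2} and Liu--Soffer \cite{LS} split bounded solutions into a free wave and a compact or weakly localized part; see \cite{HJW} for recent work. These results do not identify the localized part. That it should consist of solitary waves for \emph{generic} equations with a given symmetry group is a conjecture of Komech, see \cite{CKK}. Komech--Komech \cite{KK1} proved it for a Klein--Gordon field coupled to an oscillator. They show that limit trajectories have compact time spectrum, and apply the Titchmarsh theorem. As noted in \cite{KK2}, this breaks down for Schr\"odinger equations, where the spectrum is only confined to a half-line. In our case the translation invariance makes matters worse, since the spectrum is only confined to the exterior of a parabola. Theorem~\ref{Th1} confirms the conjecture, in the sense of Definition~\ref{def:res}, within the class \eqref{GP}: the nonlinearity is exactly cubic, and the solitary waves move.

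From \cite{KK1} we take the idea of studying the spectrum of limit trajectories, and from \cite{Tao2} the way of showing that they are nonradiative. That a generic perturbation should make non-stationary states radiate is the principle behind the work of Sigal \cite{Sig}. Our inclusions are inspired by the fact that corners and small sources always radiate \cite{BPS,BL}. The new point is to iterate their effect. Outside a compactly supported guide, a nonradiative solution $v$ has its spectrum outside the parabola. Suppose that some polynomial in the values $v(t,y_j,z)$ has the same property, and that this persists under perturbations of the guide. A tiny inclusion creates a logarithmic singularity, whose coefficient must then have the property as well, and this gives a new polynomial. Inclusions in $a$ and in $V$ thus generate a large family of constraints. These force the transverse profile of $v$ to remain on a fixed curve, up to a phase, and the free equation then forces a uniform motion.

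\subsection*{Organization of the paper}
Section~\ref{S:lin} contains linear estimates. In Section~\ref{S:nr} we show that limits of bounded solutions are nonradiative, and we locate their spectrum. The inclusions are analyzed in Section~\ref{S:pert}, and the resulting constraints are solved in Section~\ref{S:rig}. Both theorems are proved in Section~\ref{S:end}.

\subsection*{Notations}
The variables dual to $(t,y,z)$ are $(\omega,\eta,\zeta)$. We set
\[
P=i\pa_t+\Delta_x=\Delta_y-L,\qquad L=-i\pa_t-\pa_z^2,\qquad U(t)=e^{it\pa_z^2}.
\]
Thus $L=U(t)(-i\pa_t)U(-t)$ has symbol $\tau=\omega+\zeta^2$, and \eqref{GP} reads $Pu=S$, with $S=Vu-a|u|^2u$. We write $u(y)$ for the function $(t,z)\mapsto u(t,y,z)$. The complex scalar product of $L^2(\R^3)$ is $(\cdot,\cdot)$, and $\la f,g\ra=\RE\int f\bar g\,dt\,dz$. Throughout, $s=3/5$, and $\h$ denotes $L^2(\R_z)$ or $H^s(\R_z)$. The latter space is an algebra contained in $L^\infty$, and since $\frac13+s<1$,
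\begin{equation}\label{sob}
\|f\|_{L^3_yL^\infty_z}\lesssim\|f\|_{L^3_yH^s_z}\lesssim\|f\|_{H^1(\R^3)}.
\end{equation}

\section{Linear estimates and unique continuation}\label{S:lin}

\subsection{Evanescent functions}
The \emph{spectrum} of a tempered distribution in $(t,z)$ is the support of its Fourier transform. We call the distribution \emph{evanescent} if its spectrum lies in $\{\tau\ge0\}$. For a function which also depends on $y$, this is understood after testing in $y$.

For a Banach space $B$, let $\Lu B$ be the space of uniformly locally square integrable functions of $t$, with norm $\sup_{t_0}\|\la t-t_0\ra^{-1}f\|_{L^2(\R;B)}$. We set $\X^k(\h)=\Lu H^k(\R^2;\h)$, and define $\X^k(D;\h)$ in the same way for a disc $D$. If $m(\tau,\eta)$ is smooth, then
\begin{equation}\label{mult}
|m|+|\pa_\tau m|\le C\la\eta\ra^{-j}\quad\Longrightarrow\quad \|m(L,D_y)f\|_{\X^{k+j}(\h)}\lesssim C\|f\|_{\X^k(\h)} .
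\end{equation}
Indeed, after conjugation by $U(t)$, this follows from the fact that $W^{1,\infty}(\R_\tau)$ acts on $H^{-1}(\R_\tau)$ by multiplication.

\begin{lemma}[Interior regularity]\label{L:reg}
Let $D'\Subset D$ be discs and $A\ge0$. Let $u\in\X^0(D;\h)$ have its spectrum in $\{\tau\ge-A\}$ and solve $Pu=f$ for $y\in D$.

(i) For all integers $k\ge0$, $\|u\|_{\X^{k+2}(D';\h)}\lesssim\|u\|_{\X^0(D;\h)}+\|f\|_{\X^k(D;\h)}$.

(ii) If $A=0$, $f=0$, and $D$ has center $y$ and radius $R$, then for all $\gamma$,
\[
\sup_t\|\pa_y^\gamma u(t,y)\|_\h\le\Big(\frac{C(1+|\gamma|)}{R}\Big)^{1+|\gamma|}\sup_t\|u(t)\|_{L^2(D;\h)} .
\]
\end{lemma}

\begin{proof}
For $\theta\in C_c^\infty(D)$ we have
\[
(L+A+2-\Delta_y)(\theta u)=(A+2)\theta u-\theta f-2\nabla\theta\cdot\nabla_yu-(\Delta\theta)u .
\]
Apply \eqref{mult} to $\chi(\tau)/(\tau+A+2+|\eta|^2)$, where $\chi=1$ near $[-A,\infty)$ and $\chi=0$ for $\tau\le-A-1$. Each application gains one derivative on a smaller disc, and (i) follows.

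If $f=0$, then $w=U(-t)u$ is an $\h$-valued solution to $i\pa_tw+\Delta_yw=0$. So (i) also controls $\pa_tw$, and gives bounds which are pointwise in $(t,y)$. When $A=0$, the assumptions are invariant under $w\mapsto w(R^2t,Ry)$, which yields (ii) for $|\gamma|\le1$. The derivatives of $w$ satisfy the same assumptions, and the general case follows by iterating on discs of radius $R/(1+|\gamma|)$.
\end{proof}

\subsection{Unique continuation}
The next estimate is an elementary relative of those in \cite{KS,IK}.

\begin{lemma}[Carleman estimate]\label{L:car}
Let $f\in\X^0(L^2)$ be supported in $\{|y|\le R\}$, with $Pf\in\Lu L^{6/5}_yL^2_z$. For $\kappa\ge1$,
\begin{equation}\label{car}
\|e^{\kappa y_1}f\|_{\Lu L^6_yL^2_z}\le c_R(\kappa)\|e^{\kappa y_1}Pf\|_{\Lu L^{6/5}_yL^2_z},\qquad c_R(\kappa)\mathop{\longrightarrow}_{\kappa\to\infty}0 .
\end{equation}
In particular, $f=0$ if $\|Pf(t,y)\|_{L^2_z}\le W(t,y)\|f(t,y)\|_{L^2_z}$ for some $W\in L^\infty_tL^{3/2}_y$.
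\end{lemma}

\begin{proof}
Let $w=e^{\kappa y_1}U(-t)f$ and $g=e^{\kappa y_1}U(-t)Pf$. Taking the Fourier transform in $y$,
\[
\pa_t\hat w=(i\kappa^2-i|\eta|^2+2\kappa\eta_1)\hat w-i\hat g .
\]
We use Duhamel's formula from time $t-T$ when $\eta_1<0$, and from time $t+T$ when $\eta_1>0$. Since $w$ is supported in a fixed disc, $\hat w\in\Lu L^\infty_{\eta_1}L^2_{\eta_2}L^2_z$, so the boundary terms tend to zero in $L^2$ along a sequence $T\to\infty$. Hence $w(t)=\int K(t-t')g(t')dt'$, where $K(t)$ is, up to a constant of modulus one, the Fourier multiplier
\[
\mathbf 1_{\{t\eta_1<0\}}\,e^{-2\kappa|t\eta_1|}\,e^{it(\kappa^2-|\eta|^2)} .
\]
Its kernel is a tensor product. The factor in $y_2$ is $O(|t|^{-1/2})$. The factor in $y_1$ is $O(|t|^{-1/2})$ by van der Corput's lemma, and $O((\kappa|t|)^{-1})$ by direct integration. Also, $K(t)$ is a contraction on $L^2$. Therefore the norm of $K(t)$ from $L^{6/5}$ to $L^6$ of the disc is at most $C_R\min(|t|^{-2/3},\kappa^{-1}|t|^{-3/2})$. The integral of this function tends to $0$ as $\kappa\to\infty$, which proves \eqref{car}. The last assertion follows from H\"older's inequality, with $\kappa$ large.
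\end{proof}

\begin{lemma}\label{L:holm}
(i) Let $I$ be an open interval and $\Omega\subset\R^2$ a connected open set. A distribution solution to $Pw=0$ on $I\times\Omega\times\R$ which vanishes on $I\times\Omega'$, for some nonempty open $\Omega'\subset\Omega\times\R$, is zero.

(ii) An evanescent distribution which vanishes for $t$ in an open interval is zero.

Consequently, an evanescent solution to $Pw=0$ on $\R\times\Omega\times\R$ which vanishes on a nonempty open set is zero.
\end{lemma}

\begin{proof}
The only real characteristic hyperplanes of $P$ are $\{t=\text{const}\}$, so (i) is Holmgren's theorem \cite[Theorem~8.6.8]{Hor}, applied along a chain of balls. For (ii), the pairing of the distribution with $U(t)\varphi$, $\varphi\in\mathcal S(\R_z)$, is a tempered distribution in $t$ with spectrum in $[0,\infty)$. It is the boundary value of a holomorphic function in $\{\IM t>0\}$, which is zero by the reflection principle.
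\end{proof}

\section{Nonradiative solutions}\label{S:nr}

\subsection{Compactness}
Let $\cZ_\Lambda$ be the set of functions $v$ such that $\|v(t)\|_{H^1}\le\Lambda$ and $\|v(t)-v(t')\|_{H^{-1}}\le\Lambda|t-t'|$ for all $t,t'\in\R$. It is a compact metrizable space for the convergence in $L^2_{\rm loc}(\R^3)$, locally uniformly in time. Every element of $\cN(V,a)$ belongs to some $\cZ_\Lambda$.

A \emph{test wave} is a function $\psi(t)=e^{it\Delta}f$ with $\hat f\in C_c^\infty(\{\eta\neq0\})$. Such $f$ are dense in $L^2$. By non-stationary phase, $\|\la y\ra^{-2}\psi(t)\|_{L^2}\lesssim\la t\ra^{-2}$. If $u$ is a solution which is bounded in $H^1$, then $\la y\ra^2S$ is bounded in $L^2$, hence
\begin{equation}\label{cook}
\Big|\frac d{dt}(u(t),\psi(t))\Big|=|(S(t),\psi(t))|\lesssim\|\la y\ra^{-2}\psi(t)\|_{L^2}.
\end{equation}

\begin{lemma}\label{L:closed}
Suppose that $\la y\ra^2(|V_n-V|+|a_n-a|)\to0$ uniformly. If $v_n\in\cN(V_n,a_n)$ converges to $v$ in $\cZ_\Lambda$, then $v\in\cN(V,a)$.
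\end{lemma}

\begin{proof}
The convergence holds in $L^3_{\rm loc}$, so $v$ solves the equation. For each test wave, \eqref{cook} yields $|(v_n(t),\psi(t))|\lesssim\la t\ra^{-1}$ uniformly in $n$, and this bound passes to the limit.
\end{proof}

\begin{lemma}\label{L:lim}
Let $u$ be a solution on $[0,\infty)$ which is bounded in $H^1$. Let $t_n\to\infty$ and $x_n=(y_n,z_n)\in\R^3$.

(i) If $y_n=0$, a subsequence of $u(t_n+\cdot,\cdot+x_n)$ converges in $L^2_{\rm loc}(\R^3)$, locally uniformly in time, to an element of $\cN(V,a)$.

(ii) If $|y_n|\to\infty$, then $u(t_n,\cdot+x_n)\rightharpoonup0$.
\end{lemma}

\begin{proof}
By \eqref{cook}, $e^{-it\Delta}u(t)$ has a weak limit $u_+$ as $t\to\infty$. For a test wave $\psi$, set $\psi_n(t,x)=\psi(t-t_n,x-x_n)$. Then $\psi_n(0)$ is bounded in $L^2$ and tends to zero uniformly, so $(u_0,\psi_n(0))$ and $(u_+,\psi_n(0))$ tend to zero. Integrating \eqref{cook} from $t_n+T$ to $0$, or to $+\infty$, we get
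\begin{equation}\label{two}
|(u(t_n+T,\cdot+x_n),\psi(T))|\lesssim o(1)+\min_{\pm}\int_{\pm(t-T)>0}\|\la y+y_n\ra^{-2}\psi(t)\|_{L^2}\,dt .
\end{equation}
In case (i), Ascoli's theorem provides a limit $v$ which solves the equation, and \eqref{two} gives $|(v(T),\psi(T))|\lesssim\la T\ra^{-1}$.

In case (ii), we may assume that $y_n/|y_n|\to e$. By a partition of unity, we may also assume that on $\supp\hat f$, $\eta$ avoids the ray $\mp\R_+e$, for one of the two signs. Then $|y_n+2t\eta|\gtrsim|y_n|+|t|$ for $\pm t>0$. By non-stationary phase, the corresponding integral in \eqref{two}, with $T=0$, tends to zero.
\end{proof}

\subsection{Outside a compactly supported guide}
When $V$ and $a$ are compactly supported, the \emph{exterior} of the guide is the unbounded component $\Omega$ of $\R^2\setminus(\supp V\cup\supp a)$. The following is a time-dependent form of Rellich's lemma.

\begin{lemma}\label{L:rel}
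If the guide is compactly supported and $v\in\cN(V,a)$, then $v$ is evanescent for $y\in\Omega$.
\end{lemma}

\begin{proof}
Let the guide be supported in $\{|y|<R\}$, and write $y=|y|e^{i\vartheta}$. Consider
\[
g(t,y)=\theta(t)g_0(|y|)e^{il\vartheta},\qquad \hat\theta\in C_c^\infty(-\infty,0),\quad g_0\in C_c^\infty(R,\infty),\quad l\in\mathbb Z,
\]
and let $\Psi_1(t)=-i\int_{-\infty}^te^{i(t-t')\Delta_y}g(t')dt'$. At time frequency $\omega=-k^2$, $\Psi_1$ is given by the outgoing Helmholtz kernel $-\frac i4H_0^{(1)}(k|y-y'|)$. By the addition formula for Bessel functions,
\[
\Psi_1(t,y)=\int_0^\infty c(k)e^{-ik^2t}J_l(k|y|)e^{il\vartheta}dk\quad\text{for }|y|<R,
\]
with $c\in C_c^\infty(0,\infty)$. The right hand side defines a free wave $\Psi_0$ on $\R^2$ with Schwartz data.

For $\varphi\in\mathcal S(\R_z)$, set $\Psi=(\Psi_1-\Psi_0)U(t)\varphi$. Then $P\Psi=g\,U(t)\varphi$, $\Psi$ vanishes on the support of $S$, and $e^{-it\Delta}\Psi(t)$ converges in $L^2$ as $t\to\pm\infty$. Since $v$ is nonradiative, $(v(t),\Psi(t))\to0$ at both ends. Integrating the derivative of this quantity gives $\int(v,g\,U(t)\varphi)dt=0$. Hence $v$ is evanescent for $|y|>R$.

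Finally, for $\chi\in C_c^\infty(-\infty,0)$, the function $\chi(L)v$ solves $Pw=0$ for $y\in\Omega$ and vanishes for $|y|>R$. It vanishes for $y\in\Omega$ by Lemma~\ref{L:holm}~(i).
\end{proof}

\begin{remark}\label{R:ext}
By Lemma~\ref{L:reg}~(ii), the map $y\mapsto v(y)$ is then real analytic from $\Omega$ to $L^\infty(\R;H^s)$, with bounds which depend only on $\|v\|_{L^\infty H^1}$ and on the distance to $\pa\Omega$. Since $L^jv=\Delta_y^jv$ there, we also have $v(y)\in C(\R;H^s)$. Suppose that $v_n\to v$ in $\cZ_\Lambda$, where the $v_n$ are nonradiative for guides whose exteriors all contain a fixed neighborhood of $y$. Then $\pa_y^\gamma v_n(y)$ is uniformly bounded and, by interpolation in $y$, converges to $\pa_y^\gamma v(y)$ in $L^2_{\rm loc}(\R^2)$.
\end{remark}

\section{Perturbation of the guide}\label{S:pert}

Let $G$ be a polynomial in $w_1,\bar w_1,\dots,w_m,\bar w_m$. We say that $v$ \emph{satisfies $G$ on $\Omega$} if $G(v(y_1),\dots,v(y_m))$ is evanescent for all $y_1,\dots,y_m\in\Omega$. (From now on, $y_j$ denotes a point of $\R^2$.) By Remark~\ref{R:ext}, it suffices to check this on a dense set of points, and the condition passes to the limits described there. We introduce the derivations
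\[
D_j[F]=F\pa_{w_j}+\bar F\pa_{\bar w_j},\qquad X_j=D_j[|w_j|^2w_j],\qquad Y_{jk}=D_j[w_k]\quad(j\ne k).
\]
Let $\cA$ be the smallest complex vector space of polynomials which contains all the $w_j$ and is stable under all the $X_j$ and $Y_{jk}$.

\begin{proposition}\label{P:main}
Let $\cO\subset\cG$ be open and $\cC\subset\cZ_\Lambda$ be compact. Assume that $\cN(V,a)\cap\cC\neq\emptyset$ for all $(V,a)\in\cO$. Then for each compactly supported $(V,a)\in\cO$, there is $v\in\cN(V,a)\cap\cC$ which satisfies every $G\in\cA$ on the exterior of the guide.
\end{proposition}

\begin{proof}
Call a finite set $\cF$ of polynomials \emph{admissible} if the conclusion holds with $\cF$ in place of $\cA$, for every compactly supported guide in $\cO$. By Lemma~\ref{L:rel}, $\{w_1\}$ is admissible. Relabeling the variables does not change the conditions, and $\cA$ has countable dimension. By compactness, it is therefore enough to prove the following: if $\cF$ is admissible and $G\in\cF$, then so are $\cF\cup\{X_1G\}$ (the \emph{nonlinear case}) and $\cF\cup\{Y_{12}G\}$ (the \emph{linear case}).

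\smallbreak\noindent\textbf{Step 1.} \emph{The inclusions.}
Fix a compactly supported $(V,a)\in\cO$, with exterior $\Omega$, a finite set $\Sigma\subset\Omega$, and an integer $n\ge0$. In the nonlinear case we take $n=0$. Let $B_0\in C_c^\infty(\R^2)$ be nonnegative, supported in the unit disc, with integral one. For $r\to0$, set
\[
\varrho=r^{4n+4},\qquad\eps=\varrho^N,\qquad B(y)=\eps\varrho^{-2}B_0(y/\varrho).
\]
We add $\sum_{y_0\in\Sigma}B(\cdot-y_0)$ to $a$ in the nonlinear case, and to $V$ in the linear case. Since $\cO$ contains a neighborhood of $(V,a)$ defined by finitely many seminorms, we can fix $N\ge2n+\deg G+10$ such that the new guide belongs to $\cO$ for $r$ small.

Its exterior contains $\Omega$ minus the discs of radius $\varrho$ centered at the points of $\Sigma$. Admissibility provides a nonradiative solution $u=u_r\in\cC$ which satisfies $\cF$ there. Along a subsequence, $u_r\to v\in\cN(V,a)\cap\cC$, and $v$ satisfies $\cF$ on $\Omega$.

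Fix $y_0\in\Sigma$; we may assume $y_0=0$. Let $D'\Subset D\Subset\Omega$ be discs centered at $0$ such that $\overline D\cap\Sigma=\{0\}$. On $D$ we have
\[
Pu=S_0:=B\,\mathfrak f(u),\qquad \mathfrak f(u)=\begin{cases}-|u|^2u&\text{in the nonlinear case},\\ u&\text{in the linear case}.\end{cases}
\]
All the estimates below are uniform in $r$. By Sobolev embedding and \eqref{sob},
\begin{equation}\label{S0}
\|S_0\|_{\X^0(L^2)}+\|S_0\|_{\X^{-3/2}(H^s)}\lesssim\eps\varrho^{-2}.
\end{equation}

\smallbreak\noindent\textbf{Step 2.} \emph{Regular and singular parts.}
Let $A\ge1$. Choose a smooth $\chi(\tau)$, equal to $1$ for $\tau\ge-A$ and to $0$ for $\tau\le-A-1$, and $\phi\in C_c^\infty(\R^2)$, equal to $1$ for $|\eta|^2\le2A+2$. Set
\[
m(\tau,\eta)=\frac{\chi(\tau)(1-\phi(\eta))}{|\eta|^2+\tau},\qquad e=-m(L,D_y)S_0,\qquad p=\chi(L)u-e .
\]
The symbol $m$ satisfies \eqref{mult} with $j=2$. Thus $p$ is bounded in $\X^0(H^s)$, its spectrum lies in $\{\tau\ge-A-1\}$, and $Pp=\chi(L)\phi(D_y)S_0$ on $D$. The right hand side is bounded in every $\X^k(H^s)$. By Lemma~\ref{L:reg}~(i), $p$ and $Lp$ are bounded in every $\X^k(D';H^s)$. Hence
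\begin{equation}\label{p}
\sup_{t\in\R,\,y\in D'}\|\pa_y^\gamma p(t,y)\|_{H^s}\le C_\gamma\quad\text{for all }\gamma .
\end{equation}
By Lemma~\ref{L:rel}, the restriction of $(1-\chi(L))u$ to $D$ is supported in $\{|y|\le\varrho\}$. Its image by $P$ is $(1-\chi(L))S_0$, so we can apply \eqref{car} with $\kappa=1$. We obtain
\begin{equation}\label{e}
\begin{gathered}
u=p+e\quad\text{on }D\cap\{|y|>\varrho\},\\
\|e\|_{\X^2(L^2)}+\|u-p\|_{\Lu L^6(D;L^2)}\lesssim\eps\varrho^{-2}.
\end{gathered}
\end{equation}
In particular, $\pa_y^\gamma p(0)\to\pa_y^\gamma v(0)$ in $L^2_{\rm loc}(\R^2)$, by interpolation with \eqref{p}.

We claim that for a suitable $\sigma=\sigma_r$, bounded in $\Lu L^2_z$,
\begin{equation}\label{point}
S_0=\eps\,\sigma\otimes\delta_0+O(\eps r^{n+1})\quad\text{in }\X^{-3/2}(L^2).
\end{equation}
Since $B/\eps-\delta_0=O(\varrho^{1/4})=O(r^{n+1})$ in $H^{-3/2}(\R^2)$, it suffices to show that $S_0-B\sigma=O(\eps\varrho)$ in $\Lu L^1_yL^2_z$.

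In the nonlinear case, take $\sigma=\mathfrak f(p(0))$. By \eqref{sob}, \eqref{p} and \eqref{e}, $B(\mathfrak f(u)-\mathfrak f(p))$ is $O(\eps^2\varrho^{-4})$ in that space, and by \eqref{p}, $B(\mathfrak f(p)-\sigma)$ is $O(\eps\varrho)$.

In the linear case, let $\chi_1\in C_c^\infty(-\infty,0)$. The restriction of $\chi_1(L)u$ to $D$ is supported in $\{|y|\le\varrho\}$ and solves $Pw=Bw$, so it vanishes by Lemma~\ref{L:car}. Thus $u$ is evanescent on the whole of $D$. As $B$ is bounded in $C^{N-2}$, repeated use of Lemma~\ref{L:reg}~(i) shows that $u$ is bounded in $\X^N(D';L^2)$. We take $\sigma=u(0)$, the trace at $y=0$, and \eqref{point} follows. Since $L^ju=(\Delta_y-B)^ju$, we also get
\begin{equation}\label{sig}
\chi(L)\sigma=\sigma,\qquad\|L^j\sigma\|_{\Lu L^2_z}\lesssim1\quad\text{for }j\le n+1 .
\end{equation}

\smallbreak\noindent\textbf{Step 3.} \emph{Extraction of the singular part.}
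Fix $y_2,\dots,y_m\in\Omega\setminus\Sigma$, and write $u'=(u(y_2),\dots,u(y_m))$. Fix $\psi\in\mathcal S(\R^2)$ such that $\hat\psi$ is compactly supported in $\{\tau<0\}$. Fix a multi-index $\nu$ with $|\nu|\le n$, and let $K=(4n+4)N+n+1$, so that $r^K=\eps r^{n+1}$. The functions $y^\mu$ and $y^\mu\log|y|$ are linearly independent on an annulus. Hence there is a real $k\in C_c^\infty(\{1<|y|<2\})$ such that
\begin{equation}\label{k}
\int k\,y^\mu dy=0\quad(|\mu|<K),\qquad\int k\,y^\mu\log|y|\,dy=\mathbf 1_{\{\mu=\nu\}}\quad(|\mu|\le n).
\end{equation}
Let $k_r=r^{-2}k(\cdot/r)$. Since $u$ satisfies $G$ outside the inclusions,
\begin{equation}\label{zero}
\int k_r(y)\big\la G(u(y),u'),\psi\big\ra\,dy=0 .
\end{equation}
Define $\Phi(y)$ by $\la f,\Phi(y)\ra=\la D_1[f]G(p(y),u'),\psi\ra$ for all $f$. By \eqref{p}, $|\pa_y^\gamma\Phi|\le C_\gamma|\psi|$.

On the support of $k_r$ we have $u=p+e$, and $|u|\lesssim1/r$ by Lemma~\ref{L:reg}~(ii). Therefore
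\[
G(u,u')=G(p,u')+D_1[e]G(p,u')+O(r^{-\deg G}|e|^2).
\]
In \eqref{zero}, the first term contributes $O(r^K)$, by \eqref{p} and \eqref{k}. The last one contributes $O(r^{-\deg G-2}\eps^2\varrho^{-4})$, by \eqref{e}. By the choice of $K$ and $N$,
\begin{equation}\label{zero2}
\int k_r(y)\la e(y),\Phi(y)\ra\,dy=O(\eps r^{n+1}).
\end{equation}
By \eqref{point}, $e=-\eps\,m(L,D_y)(\sigma\otimes\delta_0)+O(\eps r^{n+1})$ in $\X^{1/2}(L^2)$, and the main term is $O(\eps)$ in this space. Moreover $H^{1/2}(\R^2)\subset L^4$ and $\|k_r\|_{L^{4/3}}\lesssim r^{-1/2}$. In \eqref{zero2}, we may thus replace $e$ by its main term, and $\Phi$ by its Taylor polynomial of degree $n$, at the cost of an error $O(\eps r^{n+1/2})$. Plancherel's formula in $y$ then gives
\begin{equation}\label{key}
\sum_{|\gamma|\le n}\frac{r^{|\gamma|}}{\gamma!}\big\la M_\gamma(L)\sigma,\pa_y^\gamma\Phi(0)\big\ra=O(r^{n+1/2}),
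\end{equation}
where
\[
M_\gamma(\tau)=\frac{\chi(\tau)}{(2\pi)^2}\int\frac{1-\phi(\eta/r)}{|\eta|^2+r^2\tau}\,\widehat{y^\gamma k}(-\eta)\,d\eta .
\]
On the support of the integrand, $|\eta|^2+r^2\tau\ge|\eta|^2/2$. By \eqref{k}, $\widehat{y^\gamma k}=O(|\eta|^{K-n})$ near zero. The function
\[
\Gamma_j(y)=\frac{|y|^{2j}\log|y|}{2\pi\,4^j(j!)^2}
\]
is a fundamental solution of $\Delta_y^{j+1}$, so that
\begin{equation}\label{Gam}
\frac1{(2\pi)^2}\int\frac{\widehat{y^\gamma k}(-\eta)}{|\eta|^{2j+2}}\,d\eta=(-1)^{j+1}\int y^\gamma k\,\Gamma_j\,dy\qquad(j\le n).
\end{equation}
Finally, by dominated convergence, $\pa_y^\gamma\Phi(0)$ converges in $\la t\ra^{-1}L^2(\R^2)$ to $\pa_y^\gamma\Phi_v(0)$. Here $\Phi_v$ is defined like $\Phi$, with $v$ in place of both $p$ and $u$.

\smallbreak\noindent\textbf{Step 4.} \emph{The nonlinear case.}
Here $n=0$. The symbol $M_0$ is bounded in $W^{1,\infty}$. By \eqref{Gam} and \eqref{k}, it converges pointwise to $-\chi/2\pi$, together with its derivative. Hence $M_0(L)^*\Phi(0)\to-\chi(L)\Phi_v(0)/2\pi$ in $\la t\ra^{-1}L^2$. Also, $\sigma\rightharpoonup\mathfrak f(v(0))$ in $\la t\ra L^2$. So \eqref{key} yields
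\[
\big\la\mathfrak f(v(0)),\chi(L)\Phi_v(0)\big\ra=0 .
\]
The solution $v$ does not depend on $A$. Letting $A\to\infty$, with $\chi=\chi_0(\cdot+A)$, we find that $X_1G(v(y_0),v(y_2),\dots,v(y_m))$ is evanescent. This holds for all $y_0\in\Sigma$ and, by continuity, for all $y_2,\dots,y_m\in\Omega$. We now let $\Sigma$ increase to a dense subset of $\Omega$, and extract a limit in $\cN(V,a)\cap\cC$. It satisfies $\cF\cup\{X_1G\}$.

\smallbreak\noindent\textbf{Step 5.} \emph{The linear case.}
Expanding $(|\eta|^2+r^2\tau)^{-1}$ to order $n$ in $r^2\tau$ and using \eqref{Gam}, we obtain
\[
M_\gamma(\tau)=-\chi(\tau)\sum_{j\le n}r^{2j}\tau^j\int y^\gamma k\,\Gamma_j\,dy+(\tau+i)^{n+1}R_\gamma(\tau),
\]
with $\|R_\gamma\|_{W^{1,\infty}}\lesssim r^{n+1}$. We insert this into \eqref{key}, and use \eqref{sig} and \eqref{k}. This shows that the Taylor coefficient of $y^\nu$ in
\[
\Big\la\sum_{j\le n}\frac{|y|^{2j}}{4^j(j!)^2}L^j\sigma,\ \Phi(y)\Big\ra
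\]
is $O(r^{1/2})$. As $r\to0$, $L^j\sigma\rightharpoonup L^jv(0)=\Delta_y^jv(0)$. The series $\sum_j|y|^{2j}\Delta_y^jv(0)/(4^j(j!)^2)$ is the Taylor series of the mean of $v$ over the circle with center $0$ which passes through $y$.

Identify $\R^2$ with $\mathbb C$, and set
\begin{gather*}
h_y(y')=\big\la D_1[v(y')]G(v(y),v(y_2),\dots,v(y_m)),\psi\big\ra,\\
J(y_0,y)=\frac1{2\pi}\int_0^{2\pi}h_y\big(y_0+e^{i\vartheta}(y-y_0)\big)d\vartheta .
\end{gather*}
The function $J$ is smooth near the diagonal of $\Omega\times\Omega$. We have proved that $\pa_y^\nu J=0$ at $(y_0,y_0)$, for all $y_0\in\Sigma$ and $|\nu|\le n$. Let $n\to\infty$, let $\Sigma$ increase to a dense set, and extract a limit, still denoted by $v$. Then all the $y$-derivatives of $J$ vanish on the diagonal. Differentiating along the diagonal, we see that $J$ vanishes there to infinite order.

Now $J(y+\xi,y)$ is the mean over $\vartheta$ of $h_y(y+(1-e^{i\vartheta})\xi)$, and
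\[
\frac1{2\pi}\int_0^{2\pi}(1-e^{i\vartheta})^j(1-e^{-i\vartheta})^l\,d\vartheta=\binom{j+l}{j}\neq0 .
\]
Comparing the coefficients of $\xi^j\bar\xi^l$, we infer that $h_y$ vanishes to infinite order at $y'=y$. It is analytic on the connected set $\Omega$, so $h_y\equiv0$. Taking $y'=y_2$ shows that $v$ satisfies $Y_{12}G$.
\end{proof}

We shall use only the following part of this information.

\begin{lemma}\label{L:alg}
Let $v$ be a nonradiative solution for a compactly supported guide, which satisfies every $G\in\cA$ on the exterior $\Omega$. For $y_0,y\in\Omega$ and $\mu\in\R$, set
\begin{equation}\label{fg}
f=v(y_0),\qquad g=v(y)+\mu f .
\end{equation}
Then $h(|g|^2)g$ and $h(|f|^2,|g|^2)|f|^4g$ are evanescent for every continuous function $h$ of one or two variables.
\end{lemma}

\begin{proof}
If $G$ is homogeneous of degree $l\geq1$ in $(w_j,\bar w_j)$, then $X_jG=l|w_j|^2G$. Hence $|w_1|^{2j}w_1\in\cA$ for all $j$. Next, $\cA$ contains
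\begin{align*}
Y_{12}(|w_1|^4w_1)&=3|w_1|^4w_2+2|w_1|^2w_1^2\bar w_2,\\
X_1Y_{12}(|w_1|^2w_1)&=4|w_1|^4w_2+2|w_1|^2w_1^2\bar w_2 .
\end{align*}
So it contains $|w_1|^4w_2$, and then $|w_1|^{4+2j}|w_2|^{2l}w_2$ for all $j,l\ge0$. Finally, $\cA$ is stable under $\exp(\mu Y_{21})$, which is the substitution $w_2\mapsto w_2+\mu w_1$. This proves the lemma when $h$ is a polynomial. Since $f$ and $g$ are bounded, the general case follows from the Weierstrass theorem.
\end{proof}

\section{Rigidity}\label{S:rig}

\begin{proposition}\label{P:rig}
Under the assumptions of Lemma~\ref{L:alg}, there are $\alpha,\beta\in\R$ such that $\pa_tv=i\alpha v+\beta\pa_zv$ on $\R\times\R^3$.
\end{proposition}

\begin{proof}
If $v$ vanishes for $y\in\Omega$, then $v=0$ by Lemma~\ref{L:car} and \eqref{sob}. So we may fix $y_0\in\Omega$ such that $f=v(y_0)\not\equiv0$. Below, $g$ is any of the functions in \eqref{fg}; this includes $g=f$.

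\smallbreak\noindent\textbf{Step 1.} \emph{The function $g$ is smooth on $\{g\neq0\}$.}
Fix a point of this set. Let $F=h(|g|^2)g$, where $h$ vanishes near $0$ and $F=g$ near the point. We first show that
\begin{equation}\label{cone}
\supp F\subset\{|z|\le C(1+|t|)\}.
\end{equation}
By Remark~\ref{R:ext}, $v$ is H\"older continuous in $x$ near the lines $\{y\}\times\R$ and $\{y_0\}\times\R$, uniformly in $t$. Thus there is $m_0>0$ such that $v(t)$ has mass at least $m_0$ in $\R^2\times[z-1,z+1]$ whenever $F(t,z)\ne0$. On the other hand, let $\theta$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. The local conservation of mass gives
\[
\int\theta(z/R)|v(t)|^2dx\le\int\theta(z/R)|v(0)|^2dx+C|t|/R .
\]
The right hand side is smaller than $m_0$ if $R$ is a large multiple of $1+|t|$. This proves \eqref{cone}.

Let $F_\zeta(t)=\int F(t,z)e^{-i\zeta z}dz$. Since $F$ is evanescent, $F_\zeta$ has its time spectrum in $[-\zeta^2,\infty)$. Testing against a function whose spectrum is a compact subset of $(-\infty,0)$, and differentiating at $\zeta=0$, we see that the moments $m_j(t)=\int z^jF\,dz$ have their spectrum in $[0,\infty)$. By \eqref{cone}, $|m_j(t)|\le C(C|t+i|)^{j+1}$. Hence $m_j/(t+i)^{j+1}$ extends to a holomorphic function on $\{\IM t>0\}$, bounded by $C^{j+2}$.

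Summing the series $F_\zeta=\sum_j(-i\zeta)^jm_j/j!$, we find that $F_\zeta/(t+i)$ is holomorphic there, with modulus at most $Ce^{C|\zeta||t+i|}$. It is bounded on the real axis. By the Phragm\'en--Lindel\"of principle, $e^{iC|\zeta|t}F_\zeta/(t+i)$ is bounded in the half-plane. Therefore
\[
\supp\hat F\subset\{\omega\ge-C|\zeta|\}.
\]
Let $q=q_0((\omega+C^2+1)/(1+\zeta^2))$, where $q_0$ is smooth, $q_0=1$ on $[-\frac14,\infty)$ and $q_0=0$ on $(-\infty,-\frac12]$. Then $q=1$ near $\supp\hat F$, and $1+|\tau|\gtrsim1+|\omega|+\zeta^2$ on $\supp q$. So $q_l=q/(\tau+i)^l$ is a symbol of class $S^{-l}_{1/2,0}$, and its convolution kernel is a Schwartz function away from the origin. We have $F=q_l(D)(L+i)^lF$. Near the chosen point, $(L+i)^lF=(L+i)^lg$, which is bounded by Remark~\ref{R:ext}. Hence $F\in H^l$ near this point, for every $l$.

\smallbreak\noindent\textbf{Step 2.} \emph{The set}
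\[
\mathcal R_t=\big\{(|f(t,z)|^2,|g(t,z)|^2):z\in\R\big\}\cap(0,\infty)^2
\]
\emph{does not depend on $t$.}
It is closed in $(0,\infty)^2$, because $f(t)$ and $g(t)$ vanish at infinity. Suppose that some point belongs to $\mathcal R_{t_1}\setminus\mathcal R_{t_0}$, and let $h$ be equal to $1$ at this point and supported very close to it. Since $f,g\in C(\R;L^\infty)$, the function $h(|f|^2,|g|^2)|f|^4g$ vanishes for $t$ near $t_0$, but not at $t=t_1$. This contradicts Lemmas~\ref{L:alg} and \ref{L:holm}~(ii). In particular, taking $g=f$,
\begin{equation}\label{sup}
\|f(t)\|_{L^\infty}\ \text{is a positive constant.}
\end{equation}

\smallbreak\noindent\textbf{Step 3.} \emph{A first order equation.}
By Step~1, there is an open rectangle $O\subset\R^2_{t,z}$ on which $f$ is smooth, $\inf_O|f|>0$ and $\pa_z|f|\ne0$. Set
\[
\beta=\frac{\pa_t|f|}{\pa_z|f|},\qquad Z=\pa_t-\beta\pa_z .
\]
Since $Z|f|=0$, we have $Zf=i\alpha f$. The functions $\alpha$ and $\beta$ are real and smooth on $O$.

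Let $y\in\Omega$. For $\mu$ large, $g$ does not vanish on $O$, so $g$ and $v(y)$ are smooth on $O$. By Step~2, $(|f|^2,|g|^2)$ maps $O$ into $\mathcal R_0$, which has measure zero by Step~1. The Jacobian of this map therefore vanishes, which means that $Z|g|^2=0$. Writing $w=v(y)/f$, we get $Z|w+\mu|^2=0$ for all large $\mu$. Hence $Z\RE w=0$ and $\IM w\,Z\IM w=0$. By continuity $Z\IM w=0$ on the closure of $\{\IM w\neq0\}$, and this is obvious elsewhere. Thus $Zw=0$, that is,
\begin{equation}\label{first}
\mathcal Dv=0\quad\text{for }(t,z)\in O,\ y\in\Omega,\qquad\mathcal D:=\pa_t-\beta\pa_z-i\alpha .
\end{equation}
As $Pv=0$ there too, we have $[P,\mathcal D]v=0$, where
\begin{equation}\label{comm}
-[P,\mathcal D]=2\beta_z\pa_z^2+\big(\beta_{zz}+i(\beta_t+2\alpha_z)\big)\pa_z+(i\alpha_{zz}-\alpha_t).
\end{equation}

\smallbreak\noindent\textbf{Step 4.} \emph{The coefficients in \eqref{comm} vanish on $O$.}
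Suppose not. On a smaller rectangle, $v$ then solves a regular linear differential equation in $z$, of order at most two, whose coefficients do not depend on $y$. So along a segment $\{t=\text{const}\}$, the functions $y\mapsto v(t,y,z)$ stay in a space of dimension at most two. By \eqref{first}, they are only multiplied by constants along the integral curves of $Z$. Hence, for $(t,z)$ in some nonempty open set $O'$, they span a finite dimensional space of functions on $\Omega$.

This space is stable under $\Delta_y$, because $\Delta_yv=Lv$. There is thus a nonzero polynomial $\Pi$ such that $\Pi(\Delta_y)v=0$ for $(t,z)\in O'$ and $y\in\Omega$. Since $\Pi(\Delta_y)v$ is an evanescent solution to $Pw=0$, it vanishes on $\R\times\Omega\times\R$ by Lemma~\ref{L:holm}. Therefore $\Pi(L)f=0$, that is, $U(-t)f$ solves an ordinary differential equation with constant coefficients. It then remains in a bounded subset of a finite dimensional subspace of $H^s$. By one-dimensional dispersion, $\|f(t)\|_{L^\infty}\to0$ as $t\to\infty$. This contradicts \eqref{sup}.

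\smallbreak\noindent\textbf{Step 5.} \emph{Conclusion.}
By Step~4, $\alpha=\alpha_0+\alpha_1z$ and $\beta=\beta_0-2\alpha_1t$, for some real constants. These formulas extend $\mathcal D$ to an operator with polynomial coefficients which commutes with $P$. Then $\mathcal Dv$ is an evanescent solution to $Pw=0$ for $y\in\Omega$. By \eqref{first} and Lemma~\ref{L:holm}, $\mathcal Dv=0$ on $\R\times\Omega\times\R$.

After Fourier transform in $z$, the equation $\mathcal Df=0$ reads
\[
\pa_t\hat f+\alpha_1\pa_\zeta\hat f=i(\alpha_0+\beta\zeta)\hat f,\quad\text{so}\quad|\hat f(t,\zeta)|=|\hat f(0,\zeta-\alpha_1t)| .
\]
Since $f$ is nonzero and bounded in $H^s$, $\alpha_1=0$.

Finally, for $T\in\R$, the function $\tilde v(t,y,z)=e^{-i\alpha_0T}v(t+T,y,z-\beta_0T)$ solves the same nonlinear equation as $v$, and coincides with $v$ for $y\in\Omega$. The difference is compactly supported in $y$, and
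\[
|P(v-\tilde v)|\lesssim(1+|v|^2+|\tilde v|^2)|v-\tilde v| .
\]
By \eqref{sob} and Lemma~\ref{L:car}, $\tilde v=v$. Differentiating in $T$ completes the proof.
\end{proof}

\section{Proof of the resolution result}\label{S:end}

\begin{proof}[Proof of Theorem~\ref{Th2}]
For $\Lambda\in\mathbb N$, let $\mathcal T_\Lambda$ be the set of $v\in\cZ_\Lambda$ such that the distributions $\pa_tv$, $\pa_zv$ and $iv$ are linearly dependent over $\R$. This set is closed. If $v\ne0$, then $\pa_zv$ and $iv$ are independent, because $v(t)\in L^2$. So every $v\in\mathcal T_\Lambda$ has the form $e^{i\alpha t}v_0(y,z+\beta t)$, and the solutions which belong to $\mathcal T_\Lambda$ are solitary waves.

The open set $\cZ_\Lambda\setminus\mathcal T_\Lambda$ is a countable union of compact sets $\cC_{\Lambda,j}$. Let
\[
\mathcal B_{\Lambda,j}=\big\{(V,a)\in\cG:\ \cN(V,a)\cap\cC_{\Lambda,j}\ne\emptyset\big\}.
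\]
This set is closed, by Lemma~\ref{L:closed}. Suppose that it contains a nonempty open set $\cO$. Compactly supported guides are dense in $\cG$, so $\cO$ contains one of them. Proposition~\ref{P:main} then provides a nonradiative $v\in\cC_{\Lambda,j}$ which satisfies every $G\in\cA$ on the exterior. By Proposition~\ref{P:rig}, $v\in\mathcal T_\Lambda$, which is a contradiction. By Baire's theorem,
\[
\cG_0:=\cG\setminus\bigcup_{\Lambda,j}\mathcal B_{\Lambda,j}
\]
is a dense $G_\delta$ set. For $(V,a)\in\cG_0$, every element of $\cN(V,a)$ lies in some $\mathcal T_\Lambda$, and is therefore a solitary wave.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
If the first two cases do not occur, the local theory shows that $u$ is global and bounded in $H^1$ for $t\ge0$. Let $t_n\to\infty$. We use the profile decomposition of bounded sequences in $H^1(\R^3)$, see \cite{Ger} and \cite[Proposition~3.1]{HK}. Along a subsequence, there are points $x_n^j=(y_n^j,z_n^j)$, with $|x_n^j-x_n^l|\to\infty$ for $j\ne l$, and weak limits $\varphi^j$ of $u(t_n,\cdot+x_n^j)$, such that $\sum_j\|\varphi^j\|_{H^1}^2\le\limsup_n\|u(t_n)\|_{H^1}^2$ and
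\[
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j\le J}\varphi^j(\cdot-x_n^j)\Big\|_{L^q}=0,\qquad2<q<6 .
\]
We discard the profiles which are zero. For the others, $(y_n^j)_n$ is bounded, by Lemma~\ref{L:lim}~(ii). After a diagonal extraction and a translation of $\varphi^j$, we may assume that $y_n^j=0$. By Lemma~\ref{L:lim}~(i) and a further diagonal extraction, $u(t_n+t,y,z+z_n^j)$ converges to some $v^j\in\cN(V,a)$, with $v^j(0)=\varphi^j$. By Theorem~\ref{Th2}, each $v^j$ is a solitary wave, so $u$ resolves into solitary waves. Negative times are treated by considering $\bar u(-t)$.
\end{proof}

\end{document}
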